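\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title[Multiplicative Independence of Frobenius Eigenvalues]{Multiplicative Independence of the Frobenius Eigenvalues of Exponential Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all multiplicative relations among the Frobenius eigenvalues of the hyperkloosterman sums modulo a large prime $p$, for all parameters at once. They come only from the determinant and from complex conjugation. We prove the same for nondegenerate sums on tori and affine spaces whose critical values form a Sidon set, and deduce that the corresponding $L$-functions are irreducible and that many Artin--Schreier Jacobians are absolutely simple. Earlier results for these families were statistical. The proof lets $p$ tend to infinity in Dwork's Frobenius matrix and applies differential Galois theory to the limit.
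\end{abstract}

\section{Hyperkloosterman Sums}

Fix a prime $p$, a power $q=p^h$, a nontrivial additive character $\Theta$ of $\F_p$, and embeddings of $\overline\Q$ in $\mathbb C$ and $\overline\Q_p$. Normalize the valuation by $\ord p=1$. A regular function $f$ on $X=\mathbb G_m^n$ or $\mathbb A^n$ over $\F_q$ has the $L$-function
\[ L(f,T)=\exp\bigg(\sum_{r\ge1}\frac{T^r}{r}\sum_{x\in X(\F_{q^r})}\Theta\big(\mathrm{Tr}_{\F_{q^r}/\F_p}f(x)\big)\bigg). \]
Over any field, we call $f$ \emph{admissible} in the following two cases.
\begin{itemize}
\item[(T)] $X=\mathbb G_m^n$, the Newton polytope $\Delta$ of $f$ has the origin in its interior, and $f$ is nondegenerate with respect to $\Delta$. We put $N=n!\,\mathrm{Vol}(\Delta)$.
\item[(A)] $X=\mathbb A^n$, the degree $d\ge2$ of $f$ is prime to the characteristic, and the leading form of $f$ defines a smooth projective hypersurface (no condition if $n=1$). We put $N=(d-1)^n$.
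\end{itemize}
For admissible $f$ over $\F_q$ one has, by \cite{AS1,DL} and \cite[Th\'eor\`eme 8.4]{De},
\[ P_f(T):=L(f,T)^{(-1)^{n+1}}=\prod_{j=0}^{N-1}(1-\omega_jT)\in\Z[\zeta_p][T], \]
and every complex conjugate of $\omega_j$ has absolute value $q^{n/2}$.

The hyperkloosterman polynomial
\[ K_\lambda(x)=x_1+\cdots+x_n+\frac{\lambda}{x_1\cdots x_n},\qquad \lambda\in\overline\F_p^{\,*}, \]
belongs to case (T), with $N=n+1$. Take $\F_q=\F_p(\lambda)$. Its eigenvalues lie in $\Z_p[\zeta_p]$ and can be numbered so that
\begin{equation}\label{cong}
\omega_j(\lambda)/q^j\equiv1\pmod{1-\zeta_p}.
\end{equation}
This is due to Sperber \cite{Sp} for $p>n+2$ and to Adolphson and Sperber \cite[Theorem 1.7]{AS3} in general. We ask which multiplicative relations hold among these eigenvalues. Two kinds are forced. The product of the $\omega_j(\lambda)$ is a power of $q$ up to a root of unity, and complex conjugation carries the eigenvalues for $\lambda$ to those for $(-1)^{n+1}\lambda$. For large $p$ there are no others.

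\begin{theorem}\label{kl}
Given $n$ and $B$, the following holds for all sufficiently large $p$. Let $\Lambda\subset\overline\F_p^{\,*}$ be a set of pairwise nonconjugate elements of degree at most $B$. If $n$ is even, assume also that no element of $\Lambda$ is conjugate to an element of $-\Lambda$. Put $r=(n+1)/2$ for $n$ odd and $r=n$ for $n$ even. Then $p$ and the numbers $\omega_j(\lambda)$, for $\lambda\in\Lambda$ and $0\le j<r$, are multiplicatively independent.
\end{theorem}

Equivalently, the arguments of these $\omega_j(\lambda)$, together with $2\pi$, are linearly independent over $\Q$. This is the linear independence hypothesis for the zeros of the whole family of $L$-functions.

Theorem \ref{kl} is a case of a more general statement. Let $V_f\subset\overline\Q^{\,*}\otimes\Q$ be the $\Q$-span of the numbers $\omega_j/q^{n/2}$. Its dimension is that of Serre's Frobenius torus of the normalized Frobenius. We say that an admissible $f$ is \emph{Sidon} if $N\ge2$ and $f$ has $N$ distinct critical values $\kappa_1,\dots,\kappa_N$ whose differences $\kappa_i-\kappa_j$ $(i\neq j)$ are pairwise distinct.

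This condition is generic in case (A) if $d\ge3$, and in case (T) if $\Delta$ contains a lattice translate of three times the standard simplex. Indeed, a generic $f$ then has nondegenerate critical points, the derivative of a critical value with respect to $f$ is evaluation at the critical point, and evaluations at four distinct points are linearly independent.

We call $f$ and $f'$ \emph{related} if, over the algebraic closure, $f'$ has the same critical values as $\pm f+b$ for some sign and some constant $b$. If both are polynomials on $\mathbb A^1$, we reserve the word for the stronger condition $f'(x)=\pm f(a_1x+a_0)+b$. Let $f^{(l)}$ be obtained from $f$ by raising its coefficients to the power $p^l$.

\begin{theorem}\label{main}
For every $B$ there is a $p_0(B)$ with the following property. Let $p>p_0(B)$ and let $\mathcal F$ be a set of pairs $(f,q)$, where $q=p^h$ and $f$ is a Sidon or hyperkloosterman polynomial over $\F_q$. Assume that $n$, $h$, and the absolute values of the exponents of $f$ are at most $B$, and that the $f^{(l)}$, for $(f,q)\in\mathcal F$ and $0\le l<h$, are pairwise unrelated. Then the sum of the spaces $V_f$ is direct. Moreover $\dim V_f=N/2$ if $f$ is hyperkloosterman and $N$ is even, and $\dim V_f=N-1$ otherwise.
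\end{theorem}

There is no bound on the size of $\mathcal F$. For example, $\mathcal F$ may contain one member of every class of related Sidon polynomials in $\F_p[x]$ of degree at most $B$. For a single $f$ in characteristic zero we need only a hypothesis on the differential equation of the integrals $\int e^{zf}x^u\,dx/x$, that is, on the module $M_f$ of Section 3.

\begin{theorem}\label{hor}
Let $f$ have integer coefficients and be admissible over $\Q$. If the differential Galois group of $M_f$ contains $\SL_N$, then the reduction of $f$ modulo $p$ satisfies $\dim V_f=N-1$ for all but finitely many $p$.
\end{theorem}

\begin{theorem}\label{jac}
Whenever $\dim V_f=N-1$, the polynomial $P_f$ is irreducible over $\Q(\zeta_p)$. If $d\ge4$, $p>p_0(d)$, and $f\in\F_p[x]$ is a Sidon polynomial of degree $d$ whose critical values are permuted by no affine map other than the identity, then the Jacobian of $y^p-y=f(x)$ is absolutely simple.
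\end{theorem}

Our proof gives no explicit value for $p_0$. The classical Kloosterman sums can be treated in every odd characteristic by a more elementary argument.

\begin{theorem}\label{two}
Let $n=1$ and let $p$ be odd. If $\lambda_1,\dots,\lambda_r\in\F_q^*$ have distinct Kloosterman sums over $\F_q$, then $p$ and the unit roots of their $L$-functions over $\F_q$ are multiplicatively independent. For $q=p$ this applies to all $p-1$ parameters together.
\end{theorem}

The closest earlier results are statistical. Kowalski \cite{Ko} used the large sieve to prove independence for most curves in a family. Perret-Gentil \cite{PG} proved it for almost all $t$-tuples of hyperkloosterman or Birch sums over $\F_q$ when $t=o(\sqrt{\log q})$, and for almost all small sets of Dirichlet characters modulo a power of the variable. Those theorems allow $p$ to be fixed and $q$ to grow, which Theorem \ref{main} does not, but they single out no parameter and do not reach a complete family. Applications of independence to sums over extension fields are given in \cite{AhS,PG}. Theorem \ref{two} is an analogue of the theorem of Spie\ss\ \cite{Spi} on elliptic curves.

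Several ideas below come from elsewhere. That eigenvalues are expressed through solutions of the deformation equation goes back to Dwork \cite{Dw2}; see \cite{ASZ} for the hyperkloosterman family. Initial terms of $p$-adic expansions were used for large $p$ by Wan \cite{W} to distinguish Kloosterman sums and by Zhu \cite{Z} to find Newton polygons. The passage to the limit is in the manner of Ax and Kochen \cite{AK}, and Lemma \ref{ax} adapts an argument of Ax \cite{Ax}. The use of Sidon sets in Section 4 follows Katz \cite{K2} and Kowalski and Soundararajan \cite{KS}.

\section{Frobenius on Cohomology}

Let $f=\sum_ac_ax^a$ be admissible and write $f_i=x_i\,\partial f/\partial x_i$. In case (T) put $w(u)=\min\{t\ge0\mid u\in t\Delta\}$ for $u\in\Z^n$, and $\Gamma=\Gamma_i=\Z^n$. In case (A) put $w(u)=(u_1+\cdots+u_n)/d$ for $u\in\Z_{\ge0}^n$, and
\[ \Gamma=\Z_{>0}^n,\qquad \Gamma_i=\{u\in\Z_{\ge0}^n\mid u_j>0\text{ for }j\ne i\}. \]
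The weight $w$ is homogeneous and subadditive, and is at most $1$ on the support of $f$. Let $S$ and $S_i$ be the spans of the monomials with exponents in $\Gamma$ and $\Gamma_i$. In logarithmic coordinates they are the coefficients of the $n$-forms and $(n-1)$-forms on $X$. A bar denotes the associated graded module for $w$, and $\bar f,\bar f_i$ are the classes of $f,f_i$ in degree one.

The Koszul complex of the $\bar f_i$ on the graded differential forms is exact below degree $n$, and
\[ J_f=\bar S\Big/\sum_i\bar f_i\bar S_i \]
has dimension $N$ (\cite{Kou,AS1} in case (T), \cite[Section 3]{AS2} in case (A)). Choose $\cB\subset\Gamma$ so that the $x^u$, $u\in\cB$, form a basis of $J_f$, and order $\cB$ by increasing weight. The Hilbert series of $J_f$ is $(1-t)^n\sum_ut^{w(u)}$ in case (T) and $(t^{1/d}+\cdots+t^{(d-1)/d})^n$ in case (A). It is symmetric under $w\mapsto n-w$, by Ehrhart reciprocity in the first case. Hence
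\begin{equation}\label{sym}
w(u)\le n\quad(u\in\cB),\qquad \sum_{u\in\cB}w(u)=nN/2.
\end{equation}

Fix a multiple $e$ of $N!$ such that $ew$ is integer-valued. Let $s$ be a variable and put
\[ z=s^e,\qquad \tilde x^u=z^{w(u)}x^u,\qquad D_i=x_i\frac{\partial}{\partial x_i}+zf_i. \]
Let the coefficient ring $R$ be either a field or $W=W(\overline\F_p)$. In the latter case $f$ is the Teichm\"uller lift of an admissible polynomial, and the exactness above lifts to $W$ degree by degree. The $D_i$ define a twisted de Rham complex on the $R[s]$-span of the $\tilde x^u$. Filtered by weight, it has as associated graded the Koszul complex tensored with $R[s]$. So it is exact below degree $n$, and its top cohomology $H_f$ is free over $R[s]$ with basis $\{\tilde x^v\}_{v\in\cB}$. Furthermore, in $H_f$,
\begin{equation}\label{red}
\tilde x^{v'}=\sum_{v\in\cB,\ w(v)\le w(v')}r(v,v')\,\tilde x^v,\qquad r(v,v')\in R[s],
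\end{equation}
and for $w(v)=w(v')$ the element $r(v,v')$ is the coefficient of $x^v$ in the class of $x^{v'}$ in $J_f$.

Now let $f$ be defined over $\F_q$, with $p$ large in terms of $n$ and $e$. The same $\cB$ serves for all the $f^{(l)}$, and we use the same letters for Teichm\"uller lifts. Let
\[ \pi^{p-1}=-p,\qquad \varpi^e=\pi,\qquad \cO=W[\varpi]. \]
An extension of degree at most $N$ of the fraction field of $W[\pi]$ is tame, so the $\omega_j$ lie in $\cO$.

Put $E(t)=\exp(t+t^p/p)$. It agrees with the Artin--Hasse series in degrees less than $p^2$, so those coefficients are $p$-integral. The series $\theta_1(t)=E(\pi t)$ is Dwork's splitting function, and its coefficient of $t^j$ has valuation at least $j(p-1)/p^2$ \cite[Section 4]{Dw1}. We choose $\pi$ so that $\Theta(1)=\theta_1(1)=:\zeta_p$. Then
\begin{equation}\label{zeta}
\zeta_p\equiv\sum_{j<p-1}\pi^j/j!\pmod p.
\end{equation}
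Define
\[ F(z,x)=\prod_aE(zc_ax^a)=\exp\Big(zf(x)+\frac{z^p}{p}f^{(1)}(x^p)\Big)=\sum_{j\ge0}z^jF_j(x). \]
The monomials of $F_j$ have weight at most $j$. We have $\ord\pi^jF_j\ge j(p-1)/p^2$, and $F_j$ has coefficients in $W$ for $j<p^2$.

Set $s=\varpi$ and complete the complex $\varpi$-adically. The cohomology is unchanged, because the complex is a split resolution of a free module. Let $\psi$ send $x^{pu}$ to $x^u$ and kill the other monomials, and let $\alpha=\psi\circ F(\pi,x)$. Writing $[x^u]$ for the coefficient of $x^u$, the coefficient of $\tilde x^v$ in $\alpha(\tilde x^u)$ is
\[ a(v,u)=\pi^{w(u)-w(v)}\sum_j\pi^j[x^{pv-u}]F_j. \]
Only indices $j\ge pw(v)-w(u)$ contribute, so
\begin{equation}\label{est}
\ord a(v,u)\ge\frac{w(u)-w(v)}{p-1}+\big(pw(v)-w(u)\big)\frac{p-1}{p^2}\ge\Big(1-\frac2{p-1}\Big)w(v).
\end{equation}
Thus $\alpha$ is completely continuous. It satisfies $\alpha\circ D_i=pD_i^{(1)}\circ\alpha$, where $D_i^{(1)}$ belongs to $f^{(1)}$. Let $\Phi^{(l)}$ be the matrix of the resulting map from the cohomology of $f^{(l)}$ to that of $f^{(l+1)}$. Dwork's trace formula (see \cite{AS1} and \cite[Section 2]{AS2}; it holds for any splitting function) gives
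\[ P_f(T)=\det\big(I-T\,\Phi^{(h-1)}\cdots\Phi^{(0)}\big). \]
Write $\Phi^{(l)}=\mathrm{diag}(\pi^{(p-1)w(v)})\,g^{(l)}$ and $g=g^{(0)}$.

\begin{lemma}\label{mat}
Each $g^{(l)}$ lies in $\mathrm{GL}_N(\cO)$. With $r(v,v')$ taken for $f^{(1)}$,
\[ g(v,u)\equiv\sum_{w(v')=w(v)}r(v,v')\,\pi^{w(u)-pw(v')}\sum_{j<p^2}\pi^j[x^{pv'-u}]F_j\pmod{\varpi^{(p-1)/2}}. \]
\end{lemma}

\begin{proof}
By \eqref{red}, $\Phi^{(0)}(v,u)=\sum_{w(v')\ge w(v)}r(v,v')a(v',u)$. If $w(v')\ge w(v)+1/e$, then \eqref{sym} and \eqref{est} give $\ord a(v',u)\ge w(v)+1/(2e)$ for large $p$. These terms contribute a multiple of $\varpi^{(p-1)/2}$ to $g(v,u)$. If $w(v')=w(v)$, the terms with $j\ge p^2$ contribute to $g(v,u)$ with valuation at least $p-1-pn/(p-1)\ge1$. This proves the congruence. Its right side is integral, since only $j\ge pw(v')-w(u)$ occur.

The product of the $\omega_j$ lies in $\Z[\zeta_p]$ and has absolute value $q^{nN/2}$. Complex conjugation fixes the prime of $\Q(\zeta_p)$ above $p$, so this product has valuation $hnN/2$. By \eqref{sym}, $\prod_l\det g^{(l)}$ is a unit, and hence so is each factor.
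\end{proof}

\section{Deformation Equation}

In this section we let $p$ vary and show that $g$ tends to a solution of the deformation equation. Take an infinite set of primes with a nonprincipal ultrafilter. ``Almost all $p$'' refers to this ultrafilter. Suppose that for each $p$ we are given finitely many pairs $(f,q)$ with $f$ admissible. We assume that their number, and the case, $n$, $h$, support and $\cB$ of each, do not depend on $p$. We use one $e$ for all of them.

The ultraproduct $k$ of the fields $\overline\F_p$ is algebraically closed, of characteristic zero, and of the cardinality of the continuum, so $k\cong\mathbb C$. Each sequence $f^{(l)}$ defines a Laurent polynomial $\mathbf f^{(l)}$ over $k$; we write $\mathbf f=\mathbf f^{(0)}$. To be admissible with basis $\cB$, to be Sidon, and to be unrelated are first-order conditions on the coefficients. By \L o\'s's theorem they pass to these limits.

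Sending $\varpi$ to $s$ identifies $\cO/p$ with $\overline\F_p[s]/(s^{e(p-1)})$. Taking the coefficient of each power of $s$ therefore defines a ring homomorphism
\[ \lim:\prod_p\cO\longrightarrow k[[s]]. \]
Call a sequence in the fraction fields \emph{bounded} if its $\varpi$-adic order is bounded below for almost all $p$. Then $\lim$ extends to bounded sequences, with values in $k((s))$, and its kernel consists of the sequences whose $\varpi$-adic order tends to infinity. The derivation
\[ \delta=z\frac{d}{dz}=\frac se\frac{d}{ds} \]
is well defined on $\cO/p$ and commutes with $\lim$.

The operator $\nabla=\delta+z\mathbf f$ commutes with the $D_i$. It makes
\[ M_{\mathbf f}=\big(S\otimes k(z)\big)\Big/\sum_iD_i\big(S_i\otimes k(z)\big) \]
a differential module over $k(z)$, with basis $\{x^u\}_{u\in\cB}$. It also acts on $H_{\mathbf f}$, say by $\nabla\tilde x^u=\sum_vA(v,u)\tilde x^v$, where $A$ has entries in $k[s]$. Let $\mathsf N$ be the matrix of multiplication by $\bar{\mathbf f}^{(1)}$ on $J_{\mathbf f^{(1)}}$. It is constant and raises weights by one.

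\begin{theorem}\label{ode}
The matrix $\mathbf g=\lim g\in\mathrm{GL}_N(k[[s]])$ satisfies $\delta\mathbf g=\mathbf gA+\mathsf N\mathbf g$.
\end{theorem}

\begin{proof}
Reduce $F$ modulo $z^{p^2}$ and then modulo $p$. For exponents $u$ and $v$, the polynomial $[x^{pv}](Fx^u)$ is divisible by $z^{pw(v)-w(u)}$. Taking limits coefficientwise, we may therefore define
\[ \ell_v(x^u)=\lim z^{-pw(v)}[x^{pv}](Fx^u)\in z^{-w(u)}k[[s]]. \]
The truncation does not affect the limit, because $p^2-pw(v)\to\infty$. Extend $\ell_v$ linearly over $k((s))$, and put $\Psi(\xi)=\sum_v\ell_v(\xi)x^v$, viewed in the completed graded module. In case (A), $\Psi$ respects the conditions defining $\Gamma$ and $\Gamma_i$, since $F$ has no negative exponents.

We have the identities
\begin{align*}
x_i\frac{\partial}{\partial x_i}(Fx^u)&=F\,D_ix^u+z^pf_i^{(1)}(x^p)\,Fx^u,\\
\delta(Fx^u)&=F\,zfx^u+z^pf^{(1)}(x^p)\,Fx^u.
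\end{align*}
Take the coefficient of $x^{pv}$ and multiply by $z^{-pw(v)}$. The left side of the first identity vanishes modulo $p$. In the second, the factor $z^{-pw(v)}$ commutes with $\delta$ modulo $p$. The monomial $c_a^px^{pa}$ of $f^{(1)}(x^p)$ contributes
\[ c_a^p\;z^{p(1+w(v-a)-w(v))}\cdot z^{-pw(v-a)}[x^{p(v-a)}](Fx^u), \]
with an additional factor $a_i$ in the first identity. The number $1+w(v-a)-w(v)$ is either zero or at least $1/e$. In the latter case the contribution tends to zero. The former case is exactly the one in which $w(a)=1$ and $x^a\cdot x^{v-a}=x^v$ in the graded module. Hence
\[ \Psi(D_i\xi)=-\bar{\mathbf f}_i^{(1)}\Psi(\xi),\qquad \delta\Psi(\xi)=\Psi(\nabla\xi)+\bar{\mathbf f}^{(1)}\Psi(\xi). \]
By the first formula, $\Psi$ induces a map $M_{\mathbf f}\otimes k((s))\to J_{\mathbf f^{(1)}}\otimes k((s))$. By Lemma \ref{mat}, its matrix in the bases $\{\tilde x^u\}$ and $\{x^v\}$ is $\mathbf g$. The second formula is then the assertion.
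\end{proof}

Setting $s=0$ shows that $A(0)$ is conjugate to $-\mathsf N$, so it is nilpotent. Also
\[ Y=\exp(-\mathsf N\log z)\,\mathbf g \]
is a fundamental matrix for $\delta Y=YA$. Its entries lie in $k((s))(\log z)$, whose field of constants is $k$. The same construction applied to $f^{(l)}$ gives $\mathbf g^{(l)}$ and $Y^{(l)}$.

Divide all matrices into blocks according to weight. Call a matrix \emph{factorable} if its leading principal block minors are nonzero. It is then uniquely a product $LQU$, with $L$ and $U$ block lower and upper unipotent and $Q$ block diagonal. Since $\exp(-\mathsf N\log z)$ is block lower unipotent, $Y^{(l)}$ is factorable if and only if $\mathbf g^{(l)}$ is, and they have the same middle factor $Q^{(l)}$.

\begin{lemma}\label{eig}
Suppose that all the $Y^{(l)}$ are factorable, and let $\Pi=Q^{(h-1)}\cdots Q^{(0)}$. The eigenvalues of $f$ can be indexed by $\cB$ so that the limits
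\[ \mu_v=\lim\omega_v\,\pi^{-h(p-1)w(v)} \]
exist, and the $\mu_v$ with $w(v)=w$ are the eigenvalues of the block $\Pi_w$ of weight $w$.
\end{lemma}

\begin{proof}
Let $\hat\Phi$ be the cyclic matrix of size $hN$ built from the $\Phi^{(l)}$, with the basis reordered by weight. Then $\det(t-\hat\Phi)=\prod_j(t^h-\omega_j)$ and $\hat\Phi=\mathrm{diag}(\pi^{(p-1)w(v)})\hat g$. The matrix $\lim\hat g$ is factorable, and its middle factor is the cyclic matrix built from the $Q^{(l)}$. The block of weight $w$ of this factor has characteristic polynomial $\det(t^h-\Pi_w)$.

Fix $w$. In $tI-\pi^{-(p-1)w}\hat\Phi$, multiply each row of weight $w'<w$ by $\pi^{(p-1)(w-w')}$. In the limit, the rows of weight less than $w$ are those of $-\lim\hat g$, the rows of weight $w$ are those of $tI-\lim\hat g$, and the other rows are those of $tI$. The determinant thus tends to a nonzero multiple of $t^{hm}\det(t^h-\Pi_w)$, for some $m\geq0$.

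Put $\xi_j=\omega_j\pi^{-h(p-1)w}$. We have shown that a scalar multiple of $\prod_j(t-\xi_j)$ tends to $t^m\det(t-\Pi_w)$. On the other hand, replace $t-\xi_j$ by $1-t/\xi_j$ whenever $\xi_j$ is not bounded. This gives a scalar multiple that tends to $\prod(t-\lim\xi_j)$, the product running over the bounded $\xi_j$. So the nonzero limits of the $\xi_j$ are the eigenvalues of $\Pi_w$. A given $\omega_j$ yields a nonzero limit for at most one $w$, and there are $N$ such limits in all.
\end{proof}

\section{Differential Galois Groups}

We now compute the groups that govern the matrices $Y^{(l)}$. For differential Galois theory we refer to \cite{PS}. Let $\mathbf f$ be one of the limits of Section 3, and let $G_{\mathbf f}$ be the derived group of the identity component of the Galois group of $M_{\mathbf f}$. It does not change under a finite extension of $k(z)$.

We use two standard facts \cite{Sa,DS}. First, the dual of $M_{\mathbf f}$ is $M_{-\mathbf f}$, which is the pullback of $M_{\mathbf f}$ by $z\mapsto-z$. Second, the $x^u$, $u\in\cB$, are a $k[1/z]$-basis of the Brieskorn lattice, whose reduction modulo $1/z$ is $S/\sum\mathbf f_iS_i$. If $\mathbf f$ has $N$ distinct critical values $\kappa_j$, then by stationary phase the completion of this lattice has a $k[[1/z]]$-basis with
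\begin{equation}\label{inf}
\nabla\mathbf e_j=(\kappa_jz-n/2)\,\mathbf e_j,
\end{equation}
where $\mathbf e_j$ reduces to an element supported at the $j$-th critical point. The connection has no singularity on $\mathbb G_m$ and is regular singular at $0$.

\begin{lemma}\label{big}
If $\mathbf f$ is Sidon, then $G_{\mathbf f}=\SL_N$. If $\mathbf f$ is hyperkloosterman, then $G_{\mathbf f}$ is $\SL_N$ for $N$ odd and $\Sp_N$ for $N$ even, and the weights of $\cB$ are $0,1,\dots,n$.
\end{lemma}

\begin{proof}
For $K_\lambda$ the elements $\epsilon_i=z^ix_1\cdots x_i$, $0\le i\le n$, form a basis \cite[Theorem 1.1]{AS3}. One has $\nabla\epsilon_i=N\epsilon_{i+1}$ for $i<n$ and $\nabla\epsilon_n=N\lambda z^N\epsilon_0$. This is the pullback by $t=\lambda z^N$ of the equation $(t\,d/dt)^Ny=ty$, whose group is the one stated \cite{K1}.

Let $\mathbf f$ be Sidon. We first show that $M_{\mathbf f}$ is irreducible. By \eqref{inf}, the completion of a submodule $M'$ is spanned by the $\mathbf e_j$ with $j$ in some set $I$. The pullback of $M'$ by $z\mapsto-z$ is a submodule of the dual, and its annihilator is a submodule of $M_{\mathbf f}$ belonging to the complement of $I$. So $M'$ is the image of a horizontal projector $P$.

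The matrix of $P$ in the basis $\{\tilde x^u\}$ has entries in $k[s,1/s]$ and satisfies $\delta P+[A,P]=0$. As $A(0)$ is nilpotent, it has no pole at $s=0$. At infinity $P$ is constant and diagonal in the basis $\{\mathbf e_j\}$, so it preserves the Brieskorn lattice. Let $u_0$ be the unique element of $\Gamma$ of least weight, namely $0$ or $(1,\dots,1)$. The coefficient of $x^v$ in $P(x^{u_0})$ lies both in $z^{w(v)-w(u_0)}k[s]$ and in $k[[1/z]]$. Hence $P(x^{u_0})$ is a constant multiple of $x^{u_0}$. But the form $x^{u_0}dx/x$ vanishes at no critical point, so $x^{u_0}$ involves every $\mathbf e_j$. Thus $P$ is a scalar, and $M_{\mathbf f}$ is irreducible.

Let $G$ be its Galois group and $G_\infty\subset G$ the formal Galois group at infinity. By \eqref{inf}, $G_\infty$ is diagonal and contains the exponential torus, whose character group is the $\Z$-span of the $\kappa_j$. By the Sidon condition, this torus acts on the matrix units $E_{ij}$, $i\ne j$, by distinct nontrivial characters. So $\Lie G$ is spanned by diagonal matrices and some of the $E_{ij}$.

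The finite group $G/G^0$ belongs to an \'etale cover of $\mathbb G_m$, which is totally ramified at infinity. Hence $G=G^0G_\infty$. Fix $j$. The span of the $i$-th basis vectors with $i=j$ or $E_{ij}\in\Lie G$ is stable under $\Lie G$ and under $G_\infty$, hence under $G$. By irreducibility every $E_{ij}$ lies in $\Lie G$.
\end{proof}

\begin{lemma}\label{prod}
Let finitely many Sidon or hyperkloosterman limits $\mathbf f$ be pairwise unrelated. Then the Galois group of $\bigoplus M_{\mathbf f}$ contains $\prod G_{\mathbf f}$.
\end{lemma}

\begin{proof}
We use the Goursat--Kolchin--Ribet criterion \cite[Proposition 1.8.2]{K2}. For special linear and symplectic groups in their standard representations, it gives the conclusion unless one summand is a twist of another, or of its dual, by a module $\mathcal L$ of rank one. After changing the sign of $\mathbf f$ if necessary, suppose that $M_{\mathbf f'}\cong M_{\mathbf f}\otimes\mathcal L$. By \eqref{inf}, the exponential part of $\mathcal L$ at infinity is $bz$ for some $b$, and $\mathbf f'$ has the critical values of $\mathbf f+b$. This is a contradiction unless both are polynomials on $\mathbb A^1$.

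In that case, $\mathcal L\subset\Hom(M_{\mathbf f},M_{\mathbf f'})$ is nonsingular on $\mathbb G_m$ and regular singular at $0$. So it is given by $\delta+bz+\rho$, and $\rho\in\Z$ by \eqref{inf}. Replacing $\mathbf f$ by $\mathbf f+b$, we get $M_{\mathbf f'}\cong M_{\mathbf f}$.

The polynomial $\mathbf f$ has $d-1$ distinct critical values, so its monodromy group is $S_d$, generated by transpositions. Its Gauss--Manin system is the direct sum of the trivial module and the simple minimal extension $\mathcal N_{\mathbf f}$ of the reflection representation. The module $M_{\mathbf f}$ is the localization at $z$ of the Fourier transform of $\mathcal N_{\mathbf f}$, and that Fourier transform is the unique simple submodule of its localization. Therefore $\mathcal N_{\mathbf f}\cong\mathcal N_{\mathbf f'}$. The two monodromy homomorphisms then differ by an automorphism of $S_d$ that preserves transpositions, and such an automorphism is inner. The covers $\mathbf f$ and $\mathbf f'$ of the line are thus isomorphic, so $\mathbf f'(x)=\mathbf f(a_1x+a_0)$. This is again a contradiction.
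\end{proof}

\section{Multiplicative Relations}

We keep the setting of Section 3. The link between the two theories is the following inequality.

\begin{theorem}\label{rank}
Consider all the limits $\mathbf f^{(l)}$, for all the pairs $(f,q)$ and $0\le l<h$. Suppose that each $G_{\mathbf f^{(l)}}$ is either $\SL_N$, or $\Sp_N$ with the weights of $\cB$ distinct. Suppose also that the Galois group of $\bigoplus M_{\mathbf f^{(l)}}$ contains the product of these groups. Then for almost all $p$,
\[ \dim\sum_fV_f\ \ge\ \sum_f\operatorname{rank}G_{\mathbf f^{(h-1)}}. \]
\end{theorem}

Before proving this we derive the theorems of Section 1. Theorem \ref{rank} concerns a bounded number of pairs. The next lemma removes that restriction, using the fact that $\Q(\zeta_p)$ has only one prime above $p$.

Let $\mathcal G=\mathrm{Gal}(\overline\Q/\Q(\zeta_p))$. Let $\cV\subset\overline\Q^{\,*}\otimes\Q$ be spanned by the numbers that are units away from $p$ and have absolute value $1$ at every archimedean place. Each $V_f$ is a $\mathcal G$-submodule of $\cV$.

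\begin{lemma}\label{gal}
The space $\cV$ has no nonzero $\mathcal G$-invariant. If a sum of $\mathcal G$-submodules $V_i\subset\cV$ of dimension at most $m$ is not direct, then the sum of some $m+1$ or fewer of them is not direct.
\end{lemma}

\begin{proof}
The group $\mathcal G$ is transitive on the places above $p$. By Kronecker's theorem, $\beta\in\cV$ is zero if $\ord\sigma\beta=0$ for all $\sigma\in\mathcal G$. If $\beta$ is invariant, these valuations are equal, and they vanish by the product formula.

For a finite-dimensional $\mathcal G$-module $V$, the same remark shows that $\varphi\mapsto\ord\circ\,\varphi$ embeds $\Hom_{\mathcal G}(V,\cV)$ in $\Hom_\Q(V,\Q)$. Choose an irreducible $V$ in the kernel of $\bigoplus V_i\to\cV$. It embeds in some $V_i$, so $\dim V\le m$. The subspaces $\Hom_{\mathcal G}(V,V_i)$ of $\Hom_{\mathcal G}(V,\cV)$ are dependent, and the latter space has dimension at most $m$. So some $m+1$ or fewer of them are dependent, and the same holds for the corresponding $V_i$.
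\end{proof}

\begin{proof}[Proof of Theorems \ref{kl}, \ref{main} and \ref{hor}]
The product of all the $\omega_j/q^{n/2}$ is $\mathcal G$-invariant in $\cV$, so $\dim V_f\le N-1$. If $f$ is hyperkloosterman and $N$ is even, the sums are real. The normalized eigenvalues are then stable under inversion, and $\dim V_f\le N/2$. Call these upper bounds $r_f$.

Suppose that Theorem \ref{main} fails for infinitely many $p$. By Lemma \ref{gal}, for each such $p$ there is a subfamily, of size bounded in terms of $B$, with $\dim\sum V_f<\sum r_f$. After passing to an infinite subset of the primes, we may assume that the discrete data of Section 3 are constant, and that each member is always Sidon or always hyperkloosterman. Lemmas \ref{big} and \ref{prod} verify the hypotheses of Theorem \ref{rank}, and the ranks of the groups are the $r_f$. This is a contradiction.

Theorem \ref{hor} follows in the same way, since the limit of the reductions of $f$ is $f$ itself.

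The critical values of $K_\lambda$ are the $N$-th roots of $N^N\lambda$, and their sum is zero. So $K_\lambda$ and $K_{\lambda'}$ are related only if $\lambda'=\lambda$ or $\lambda'=(-1)^N\lambda$, and Theorem \ref{main} applies to $\Lambda$. By \eqref{cong} and the two relations above, the $\omega_j(\lambda)/q^{n/2}$ with $j<r$ span $V_{K_\lambda}$. They therefore form a basis, and Theorem \ref{kl} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jac}]
If $\dim V_f=N-1$, the only relation in $\cV$ among the normalized eigenvalues is the one given by their product. A proper factor of $P_f$ over $\Q(\zeta_p)$ would give another, by Lemma \ref{gal}.

The Frobenius eigenvalues of the Jacobian are those of the polynomials $tf$, $t\in\F_p^*$. By irreducibility they form a single orbit under $\mathrm{Gal}(\overline\Q/\Q)$. The hypothesis makes the $tf$ with $t\in\F_p^*/\{\pm1\}$ pairwise unrelated, and the normalized eigenvalues of $-tf$ are the inverses of those of $tf$. Since $N\ge3$, Theorem \ref{main} shows that all $(p-1)(d-1)$ normalized eigenvalues have distinct images in $\cV$. So every power of Frobenius has irreducible characteristic polynomial over $\Q$, and the Jacobian is simple over every finite extension of $\F_p$.
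\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Here $V_{K_\lambda}$ is the line spanned by $\omega_0(\lambda)/q^{1/2}$, which has valuation $-h/2$. By Lemma \ref{gal} it suffices to show that two such lines are distinct. If the lines for $\lambda$ and $\lambda'$ coincide, comparing valuations shows that $\omega_0(\lambda)/\omega_0(\lambda')$ is a root of unity. It is congruent to $1$ by \eqref{cong}. Since the sums are real, Hensel's lemma places it in $\Q_p(\zeta_p+\zeta_p^{-1})$, which does not contain $\zeta_p$. So it equals $1$, and the two sums are equal.

For $q=p$ the sum determines the multiset of the values $x+\lambda/x$. The sum of their squares is $-2\lambda$ when $p\ge5$. For $p=3$ the two sums are $-1$ and $2$.
\end{proof}

It remains to prove Theorem \ref{rank}, and we assume its hypotheses from now on. Let $\cK\subset k((s))(\log z)$ be generated over $k(s)$ by the entries of all the $Y^{(l)}$, for all the pairs. It is a Picard--Vessiot extension. If $Y$ is one of these matrices and $G_Y$ the corresponding factor, then $\gamma\in G_Y(k)$ acts on $\cK$ by $Y\mapsto\gamma Y$ and fixes the other matrices.

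\begin{lemma}\label{gen}
Every $Y^{(l)}$ is factorable, and each block $\Pi_w$ has distinct eigenvalues.
\end{lemma}

\begin{proof}
Suppose that a polynomial, with coefficients in the field generated by the other matrices, vanishes at $Y$. Then it vanishes at $\gamma Y$ for all $\gamma\in G_Y(k)$, and by density for all $\gamma\in G_Y(\overline\cK)$. So it is enough to obtain each property after replacing one $Y$ by some such $\gamma Y$.

If $G_Y=\SL_N$, then $\gamma Y$ may be any block diagonal matrix with the determinant of $Y$. This proves that $Y$ is factorable. Taking $Y=Y^{(h-1)}$, it also lets $\Pi$ be any block diagonal matrix of a given determinant, so the discriminants of its blocks are nonzero.

If $G_Y=\Sp_N$, the blocks have size one and only the first assertion needs proof. We must show that, of any two complete flags, the first can be moved by $\Sp_N$ to a flag opposite to the second. The pairs for which this fails form a closed set stable under $\Sp_N\times\Sp_N$. If it were nonempty, it would contain a pair of flags fixed by a Borel subgroup of $\Sp_N$, by Borel's fixed point theorem. But such a subgroup fixes only one complete flag, and the longest element of the Weyl group moves it to an opposite one.
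\end{proof}

Lemma \ref{eig} now attaches elements $\mu_v\in k((s))^*$, algebraic over $\cK$, to each pair. In the next two lemmas, $v$ runs over the disjoint union of the sets $\cB$ of all the pairs. Let $\mathcal R$ be the $k$-vector space of those $m=(m_v)$ for which
\begin{equation}\label{dlog}
\sum_vm_v\frac{\delta\mu_v}{\mu_v}\in k(s).
\end{equation}

\begin{lemma}\label{transfer}
For almost all $p$, we have $\sum_fN-\dim\sum_fV_f\le\dim_k\mathcal R$.
\end{lemma}

\begin{proof}
The left side is the rank of the lattice of integer vectors $m$ for which $\prod(\omega_v/q^{n/2})^{m_v}$ is a root of unity. This rank is constant for almost all $p$. The lattice is saturated, so a basis stays independent modulo $p$. The chosen bases thus define linearly independent vectors over $k$, and it suffices to show that these lie in $\mathcal R$.

Let $\eta_v\in\cO^*$ be $\omega_v$ divided by a power of $\varpi$. Then $\lim\eta_v$ is $\mu_v$ divided by a power of $s$. Since $p=-\varpi^{e(p-1)}$, a relation $m$ makes $\prod\eta_v^{m_v}$ a root of unity in $\cO$. As $p\nmid e$, this root of unity is a Teichm\"uller unit times $\zeta_p^b$ for some $b$. In $\cO/p$ a Teichm\"uller unit is killed by $\delta$, and $\delta\zeta_p=z\zeta_p$ by \eqref{zeta}. Hence
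\[ \sum_vm_v\frac{\delta\eta_v}{\eta_v}=bz\qquad\text{in }\cO/p. \]
In the limit, the sum in \eqref{dlog} lies in $k+kz$.
\end{proof}

\begin{lemma}\label{ax}
We have $\dim_k\mathcal R\le\sum_f\big(N-\operatorname{rank}G_{\mathbf f^{(h-1)}}\big)$.
\end{lemma}

\begin{proof}
Fix a pair $(f,q)$. Let $Y=Y^{(h-1)}=LQU$ and $\mathfrak g=\Lie G_Y$. Each $Z\in\mathfrak g$ gives a $k(s)$-derivation $\partial_Z$ of $\cK$ that commutes with $\delta$, satisfies $\partial_ZY=ZY$, and kills the other matrices. It extends uniquely to the field generated by the $\mu_v$, where it still commutes with $\delta$. It kills the $\mu_v$ of the other pairs.

For $m\in\mathcal R$ put
\[ \chi(Z)=\sum_{v\in\cB}m_v\frac{\partial_Z\mu_v}{\mu_v}, \]
where $\cB$ belongs to the fixed pair. Applying $\partial_Z$ to \eqref{dlog} gives $\delta\chi(Z)=0$, so $\chi(Z)\in k$. Therefore
\[ \pm\chi([Z,Z'])=\partial_Z\chi(Z')-\partial_{Z'}\chi(Z)=0. \]
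Since $\mathfrak g=[\mathfrak g,\mathfrak g]$, we conclude that $\chi=0$.

Differentiating $Y=LQU$ gives
\[ L^{-1}ZL=L^{-1}\partial_ZL+(\partial_ZQ)Q^{-1}+Q(\partial_ZU)U^{-1}Q^{-1}. \]
So $(\partial_Z\Pi)\Pi^{-1}=(\partial_ZQ)Q^{-1}$ is the block diagonal part of $L^{-1}ZL$. Let $\varepsilon_v$ be the rank one spectral projector for $\mu_v$ within its block, which exists by Lemma \ref{gen}. Then
\[ \frac{\partial_Z\mu_v}{\mu_v}=\tr\big((\partial_Z\Pi)\Pi^{-1}\varepsilon_v\big)=\tr\big(ZL\varepsilon_vL^{-1}\big). \]
Thus $C=L\big(\sum_{v\in\cB}m_v\varepsilon_v\big)L^{-1}$ is orthogonal to $\mathfrak g$ for the trace form. The matrix $C$ is diagonalizable, with eigenvalues $m_v$.

If $\mathfrak g=\mathfrak{sl}_N$, then $C$ is a scalar and the $m_v$, $v\in\cB$, are all equal. If $\mathfrak g=\mathfrak{sp}_N$, then $C$ is self-adjoint for the symplectic form. Its eigenspaces are then nondegenerate, so each value occurs an even number of times among the $m_v$. The projection of $\mathcal R$ to $k^{\cB}$ therefore lies in a line in the first case, and in a finite union of subspaces of dimension $N/2$ in the second. In both cases its dimension is at most $N-\operatorname{rank}G_Y$. Summing over the pairs proves the lemma.
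\end{proof}

Lemmas \ref{transfer} and \ref{ax} together give Theorem \ref{rank}.

\end{document}
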